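# The no-slip paradox and Tanner's law for the thin-film equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two problems on contact-line motion in one space dimension. First, for every $n\ge3$, weak solutions of $h_t+(h^nh_{xxx})_x=0$ with finite dissipation have constant support. This was known for $n\ge4$; the physical no-slip case is $n=3$. Second, as the slip length vanishes, a spreading droplet converges on the logarithmic time scale to a parabola whose contact points obey Tanner's law. This was known only conditionally. Both proofs build on an idea of Benzi, Bertsch and Deangelis: replace the interface by logarithmically many nearby levels.

## 1. Results

Throughout, integrals involving second or third derivatives of a nonnegative function are taken over its positivity set.

### 1.1 The no-slip paradox

Huh and Scriven [HS] observed that a contact line moving without slip dissipates energy at an infinite rate. For the thin-film equation
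$$h_t+(h^nh_{xxx})_x=0,\tag{1}$$
the corresponding conjecture is that the support is constant in time when $n\ge3$; see the introductions of [DF, U].

Constancy is known for $n\ge4$ [BF, BBDP]. Knüpfer and Velázquez [KV] prove it for $n=3$ under additional assumptions on the growth and the time derivative near the contact point. Taranets and Chugunova [TC] obtain related results under structural assumptions there. We make no assumption on the free boundary.

Let $\Omega\subset\mathbb R$ be an open interval. A *weak solution* is a nonnegative $h\in C(\Omega\times[0,T])$ with $h_{xxx}\in L^2_{\rm loc}(\{h>0\})$ such that
$$f:=h^{n/2}h_{xxx}\mathbf 1_{\{h>0\}}\in L^2(\mathcal K\times(0,T))\quad\text{for all compact }\mathcal K\subset\Omega,$$
and $h_t+(h^{n/2}f)_x=0$ in distributions. There is then a continuous mass function $M$, unique up to a constant, with
$$M_x=h,\qquad M_t=-h^{n/2}f.$$

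Call $h$ *conservative* if $\inf_xM$ and $\sup_xM$, which may be infinite, are independent of $t$. This covers no-flux solutions on a bounded interval, periodic solutions, and bounded solutions on $\mathbb R$ with finite total dissipation. In particular it covers the solutions constructed in [BF] for arbitrary nonnegative $H^1$ data.

**Theorem 1.** *If $n\ge3$ and $h$ is a conservative weak solution of (1), then $\operatorname{supp}h(\cdot,t)$ is independent of $t\in[0,T]$.*

The exponent is sharp, since source-type solutions spread for $0<n<3$ [BPW].

### 1.2 Tanner's law

Now allow slip. Fix $1\le\nu<3$, where $\nu=2$ is Navier slip, and set
$$m(h)=h^3+\varepsilon^{3-\nu}h^\nu,\qquad L=\ln(1/\varepsilon).$$
On $\Omega=(0,R)$ consider the no-flux problem
$$h_t+L\,(m(h)h_{xxx})_x=0,\qquad h(\cdot,0)=h_0.\tag{2}$$
The law of Voinov and Tanner [V, T] predicts a parabolic limit whose contact points advance with speed $\theta^3/3$, where $\theta$ is the contact slope of the parabola.

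Giacomelli and Otto [GO] proved the resulting spreading rate up to multiplicative constants. Giacomelli, Gnann and Otto [GGO] proved the law for travelling waves. Delgadino and Mellet [DM] proved that the apparent wetted length grows at least at the predicted rate. They obtained the law itself under two unverified hypotheses: that the limiting wetted set is an interval, and that $\iint hh_{xx}^2$ converges without defect.

To specify the solutions, put
$$E(u)=\tfrac12\int u'^2,\qquad D(u)=L\int m(u)u'''^2,\qquad B_\varepsilon(s)=\frac1L\int_0^s\!\int_r^\infty\frac{v}{m(v)}\,dv\,dr,$$
$$\mathcal T_\phi(u)=\int\Big(\phi\,uu''^2-\tfrac56\phi'u'^3-\tfrac12\phi''uu'^2\Big).$$
We use the usual zero-contact-angle solutions. These are nonnegative no-flux weak solutions of (2), continuous on $\overline\Omega\times[0,\infty)$, with the following properties.

* **(a)** For a.e. $t$, $h(\cdot,t)\in C^1(\overline\Omega)$ and $h_x=0$ on $\partial\Omega$.
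* **(b)** $E(h(t))+\int_s^tD(h)\le E(h(s))$ for $s=0$ and a.e. $s>0$, and all $t>s$.
* **(c)** For $\phi\equiv1$ and for $0\le\phi\in C_c^\infty(\Omega)$,
$$\int\phi B_\varepsilon(h(t))-\int\phi B_\varepsilon(h_0)\ge\int_0^t\mathcal T_\phi(h)+L\int_0^t\!\!\int\phi'B_\varepsilon'(h)m(h)h_{xxx}.$$

The standard positive approximation produces such solutions; see [BF, BBDP, BP] and, for this mobility, [DM, §§2–3]. The case $s>0$ of (b) is explained after (16).

**Theorem 2.** *Let $0\le h_0\in H^1(\Omega)$ have mass one, with $\{h_0>0\}=(a_0,b_0)\Subset\Omega$. Let $h^\varepsilon$ be any solutions of (2) satisfying (a)–(c). Define*
$$\ell(t)=\big((b_0-a_0)^7+1008\,t\big)^{1/7},\qquad a=\frac{a_0+b_0-\ell}2,\qquad b=\frac{a_0+b_0+\ell}2,$$
*and let $T_*$ be the first time at which $a=0$ or $b=R$. Then, as $\varepsilon\to0$,*
$$h^\varepsilon(\cdot,t)\to\frac{6\,(x-a(t))_+(b(t)-x)_+}{\ell(t)^3}\quad\text{in }H^1(\Omega),$$
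*locally uniformly in $t\in(0,T_*)$. Also $B_\varepsilon(h^\varepsilon(t))\to\mathbf 1_{(a(t),b(t))}$ in $L^1$ for these $t$. The contact slope $\theta=6/\ell^2$ satisfies*
$$\dot b=-\dot a=\theta^3/3.$$

The initial droplet need not be parabolic or symmetric. We do not treat merging droplets, higher dimensions, or the range $\nu<1$ also allowed in [DM].

### 1.3 Method

For a degenerate second-order equation, Benzi, Bertsch and Deangelis [BBD] replace the interface velocity by an average of level-set velocities. Their weight has total mass of order $|\ln\varepsilon|$, so a bounded flux forces the average velocity to be small.

In Theorem 1 we track the front at a small height $\eta$. Among logarithmically many heights, some carry almost no dissipation. A maximization selects a point where this controls the motion, even if infinitely many droplets accumulate at the front.

In Theorem 2 we average the positions of logarithmically spaced mass levels. For one particular weight, the average velocity obeys a sharp bound in terms of the dissipation. We then match upper and lower bounds, in the spirit of [SS], using the entropy of [DM].

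Both proofs use the classical quantity
$$S=u'^2-2uu'',\qquad S'=-2uu'''.\tag{3}$$

## 2. Two elementary lemmas

**Lemma 3.** *Let $n\ge3$. Let $0\le u\le K$ be continuous on a compact interval and locally $H^3$ where positive. Suppose $H=u(x_0)>0$ and $\kappa=u''(x_0)>0$ at an interior point. Assume either that $x_0$ is at distance at least $2\sqrt{K/\kappa}$ from the ends, or that $u\in C^1$ with $u'=0$ at the ends. Then*
$$\int u^nu'''^2\ge c_nH^{n-1/2}\kappa^{5/2}.$$

*Proof.* By reflection assume $u'(x_0)\ge0$. To the right of $x_0$, as long as $u''\ge\kappa/2$, we have $u'>0$ and $u\ge H+\kappa(x-x_0)^2/4$. Under either hypothesis there is therefore a first point $x_1>x_0$ with $u''=\kappa/2$. Hence
$$\frac{\kappa^2}4\le\int_{x_0}^{x_1}u^nu'''^2\int_0^\infty\frac{dy}{(H+\kappa y^2/4)^n}\le CH^{1/2-n}\kappa^{-1/2}\int u^nu'''^2.\qquad∎$$

The next lemma is a form of the standard trace inequality. It matters that the interval does not shrink.

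**Lemma 4.** *Let $I$ be an interval of length $2r$, let $N\in H^1(t_0,t_1;L^2(I))\cap L^2(t_0,t_1;H^4(I))$, and put $Z=N(t_1)-N(t_0)$. With an absolute constant $C$,*
$$\frac{\|Z\|_\infty}r+\|Z_x\|_\infty\le C\big(r\|N_t\|_{L^2_{x,t}}\|N_{xxxx}\|_{L^2_{x,t}}\big)^{1/2}+Cr^{-3/2}\int_{t_0}^{t_1}\|N_t\|_{L^2(I)}\,dt.$$

*Proof.* Rescale to $r=1$. Let $\Pi$ be the $L^2(I)$ projection onto cubic polynomials. The last term bounds $\|\Pi Z\|_{C^1}$.

For $W=(1-\Pi)N$ we have $\|W\|_{H^4}\le C\|N_{xxxx}\|_2$ and $\|W_t\|_2\le\|N_t\|_2$. Extend $W$ to $\mathbb R$ by an operator bounded on both $L^2$ and $H^4$. Every real $g\in H^1(t_0,t_1)$ satisfies
$$|g(t_1)-g(t_0)|^2\le2\Big|\big[g|g|\big]_{t_0}^{t_1}\Big|\le4\int|g||g'|.$$
Apply this to the real and imaginary parts of $\widehat W(\xi,\cdot)$, multiply by $(1+\xi^2)^2$, and integrate. This gives
$$\|W(t_1)-W(t_0)\|_{H^2}^2\le C\int\|W\|_{H^4}\|W_t\|_2\,dt.$$
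Conclude by the embedding $H^2\subset C^1$. ∎

## 3. Proof of Theorem 1

The equation enters only through $M_x=h$ and $|M_t|\le h^{n/2}|f|$. The argument is therefore invariant under reflection and time reversal.

Fix a compact interval $\mathcal K\subset\Omega$. In this section, $D(t)$, $D^\lambda(t)$ and $D_\eta(t)$ denote the integrals of $f(\cdot,t)^2$ over
$$\mathcal K,\qquad \mathcal K\cap\{h\le3\lambda\},\qquad \mathcal K\cap\{\eta/4\le h\le5\eta\},$$
respectively. Dominated convergence gives $\int_0^TD^\lambda\to0$ as $\lambda\to0$. Since $\sum_j\int_0^TD_{2^{-j}}<\infty$ and $\sum_j1/j=\infty$, there is a sequence $\eta_j\to0$ with
$$\ln(1/\eta_j)\int_0^TD_{\eta_j}\,dt\to0.\tag{4}$$

### 3.1 Tracking one front

Fix $c<c'<B$ in $\mathcal K$, and suppose $h(B,t)>0$ for $0\le t\le\tau$. For $0<\eta<\lambda<1$ define
$$\Phi(x,t)=x-\max\{h(x,t),\eta\}-\frac{M(x,t)}\lambda,\qquad p(t)=\max_{c\le x\le B}\Phi(x,t).$$
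The function $p$ is continuous. Call $t$ *good* if $\Phi(\cdot,t)$ has a maximizer in $[c',B]$ and $h(\cdot,t)\le\lambda$ somewhere in $[c,c']$.

**Proposition 5.** *Let $\lambda$ be small, and let $\eta$ be small depending on $\lambda$. If $t'\le\tau$ and all times in $[0,t']$ are good, then*
$$p(t')\ge p(0)-e(\lambda,\eta),$$
*where $e$ is independent of $t'$ and $\lim_{\lambda\to0}\limsup_{j\to\infty}e(\lambda,\eta_j)=0$.*

*Proof.* Set
$$\gamma=(1+D)^{1/2}\Big(C(D^\lambda)^{1/2}+C_\lambda\ln(1/\eta)^{3/8}D_\eta^{1/2}\Big),\qquad e=\lambda+\int_0^T\gamma.$$
Here $C$ and $C_\lambda$ are sufficiently large, $C$ is independent of $\lambda$ and $\eta$, and $C_\lambda$ is independent of $\eta$. The asserted limit follows from (4) and Cauchy–Schwarz.

Let $t_0$ be the last time in $[0,t']$ with $p(t_0)\ge p(0)-\int_0^{t_0}\gamma$. We may assume $t_0<t'$. Then
$$p(t)<p(t_0)-\int_{t_0}^t\gamma\qquad(t_0<t\le t').\tag{5}$$

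**Step 1: the maximizer.** Let $x_0\ge c'$ maximize $\Phi(\cdot,t_0)$ and put $H=h(x_0,t_0)$.

If $H>\lambda$, moving left to the nearest point with $h=\lambda$ increases $\Phi$. Such a point exists because $t_0$ is good. Thus $H\le\lambda$. As $h$ is bounded below near $B$, it follows that $[x_0-\varrho,x_0+\varrho]\subset[c,B]$ for some $\varrho\in(0,1)$ independent of $t_0$, $\eta$ and small $\lambda$.

If $H<\eta$, then $\Phi_x=1-h/\lambda>0$ near $x_0$, which is impossible. Hence $\eta\le H\le\lambda$.

**Step 2: a stopping time.** Let $r\le H/8$ be maximal such that
$$H/2\le h(\cdot,t_0)\le2H\quad\text{on }I=[x_0-r,x_0+r].$$
Consider the continuous function
$$\Delta(t)=\|h(t)-h(t_0)\|_{L^\infty(I)}+r^{-1}\|M(t)-M(t_0)\|_{L^\infty(I)}.$$
Since $r\le\lambda$, testing the maximum at $x_0$ gives $p(t)\ge p(t_0)-\Delta(t)$. If $\Delta<H/8$ throughout $[t_0,t']$, the proposition follows.

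Otherwise let $t_1$ be the first time with $\Delta=H/8$. We will prove $H/8\le\int_{t_0}^{t_1}\gamma$, contradicting (5).

On $I\times[t_0,t_1]$ we have $3H/8\le h\le17H/8$. Put $D_I=\int_If^2$ and $\Lambda=H^{n/2}r^{-3/2}$. Lemma 4, applied to $M$, gives
$$H\le C\Big(r\int_{t_0}^{t_1}D_I\Big)^{1/2}+C\Lambda\int_{t_0}^{t_1}D_I^{1/2}.$$
Using $r\le H$ and Young's inequality,
$$H\le C\int_{t_0}^{t_1}\big(D_I+\Lambda D_I^{1/2}\big)\,dt.\tag{6}$$

**Step 3: bounding $\Lambda$.** Fix a.e. $t\in(t_0,t_1)$. Suppose that $h_{xx}(\cdot,t)\ge H/(200r^2)$ somewhere in $I$. This curvature is at least a constant times $1/\lambda$, so Lemma 3 applies for small $\lambda$. It gives $H^{n+2}r^{-5}\le CD(t)$, and hence
$$\Lambda\le C(1+D(t))^{1/2}.\tag{7}$$
We now distinguish three cases.

*Case 1: $r=H/8$.* Then $\Lambda\le CH^{(n-3)/2}\le C$, so (7) holds.

*Case 2: $r<H/8$ and $H\ge2\eta$.* Maximality of $\Phi(x_0,t_0)$ gives, for $x\in I$,
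$$\max\{h(x,t_0),\eta\}\ge H+\int_{x_0}^x\Big(1-\frac{h(y,t_0)}\lambda\Big)dy\ge H-r\ge\frac{7H}8.$$
Thus $h(\cdot,t_0)\ge7H/8$ on $I$. By maximality of $r$, it equals $2H$ at an endpoint. The second difference $h(x_0+r)+h(x_0-r)-2h(x_0)$ is therefore at least $7H/8$ at time $t_0$, and at least $3H/8$ at time $t$. So (7) holds again.

*Case 3: $r<H/8$ and $H<2\eta$.* By uniform continuity, choose $l=l(\lambda)\le\varrho$ so that $h(\cdot,t)$ oscillates by at most $\lambda/4$ on subintervals of $\mathcal K$ of length $l$. Require $\eta\le\min\{l,\lambda/12\}$. Then $h(\cdot,t)\le\lambda/2$ on $[x_0,x_0+l]$.

By (5), $\Phi(x,t)\le\Phi(x_0,t_0)$. For $x_0+r\le x\le x_0+l$ this implies
$$\max\{h(x,t),\eta\}\ge H+\frac{x-x_0}2-\frac{rH}{8\lambda}\ge H+\frac{x-x_0}4>\eta.$$
Consequently $h(x,t)\ge(H+|x-x_0|)/4$ on $I'=[x_0-r,x_0+l]$. By (3),
$$\operatorname*{osc}_{I'}S\le2\Big(D\int_{I'}h^{2-n}\Big)^{1/2}\le C\big(DH^{3-n}\ln(1/\eta)\big)^{1/2}.$$

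On $[x_0+l/2,x_0+l]$ we have $l/8\le h\le1$. There $|h_{xx}|\le Cl^{-2}+C_\lambda D^{1/2}$, and $|h_x|\le2/l$ at some point. Evaluating $S$ at that point, we obtain
$$\sup_{I'}S^2\le C_\lambda H^{3-n}\ln(1/\eta)(1+D).$$

By maximality of $r$, the value of $h(\cdot,t)$ at one endpoint of $I$ differs from $h(x_0,t)$ by at least $H/4$. So somewhere in $I$,
$$S+2hh_{xx}=h_x^2\ge\frac{H^2}{16r^2}.$$
At that point either $h_{xx}\ge H/(200r^2)$, which gives (7), or $S\ge H^2/(32r^2)$. In the latter case, since $n\ge3$ and $H\le1$,
$$\Lambda\le\big((H/r)^4H^{n-3}\big)^{3/8}\le C_\lambda\ln(1/\eta)^{3/8}(1+D)^{1/2}.$$

In every case $D_I\le D^\lambda\le D$, and in Case 3 also $D_I\le D_\eta$. Thus (6) yields $H/8\le\int_{t_0}^{t_1}\gamma$, the required contradiction. ∎

### 3.2 Dry intervals stay dry

The set of times at which $h$ vanishes on a given open interval is closed. It suffices to show that it is open. By time translation and reversal, we need only prove that a maximal dry interval $(\alpha,\beta)$ of $h(\cdot,0)$ stays dry for a short positive time. Normalize $M(\cdot,0)=0$ on it.

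Suppose first that $\alpha,\beta\in\Omega$. Put $c=(\alpha+\beta)/2$, $\delta=(\beta-c)/10$ and $c'=c+7\delta$. Choose $A\in(\alpha-\delta,\alpha)$, $B\in(\beta,\beta+\delta)$ and $\tau>0$ so that $h(A,t),h(B,t)>0$ on $[0,\tau]$. Take $\mathcal K=[A,B]$. Let $p^+=p$, and let
$$p^-(t)=\max_{A\le x\le c}\big(-x-\max\{h,\eta\}+M/\lambda\big)$$
be its mirror image. Initially $p^+\ge\beta-\eta$ and $p^-\ge-\alpha-\eta$.

Consider a time at which
$$p^+\ge\beta-\delta,\qquad p^-\ge-\alpha-\delta.\tag{8}$$
Maximizers $x^\pm$ then satisfy $M(x^+)\le2\delta\lambda$ and $M(x^-)\ge-2\delta\lambda$. Since $M$ is nondecreasing in $x$,
$$|M|\le2\delta\lambda\quad\text{on }[x^-,x^+]\ni c.\tag{9}$$
Hence $x^+\ge p^++M(x^+)/\lambda\ge c'$ and $\int_c^{c'}h\le4\delta\lambda<\lambda(c'-c)$. So this time is good for $p^+$, and likewise for $p^-$.

Take $\lambda$ small and then $\eta=\eta_j$ small, so that $e+\eta<\delta$ for both fronts. Proposition 5 and continuity show that (8) persists on $[0,\tau]$.

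Letting $\lambda\to0$ in (9) gives $M(c,t)=0$. Therefore $M(x^+,t)\ge0$, and
$$x^+\ge\beta-\eta-e,\qquad M(x^+,t)\le2\delta\lambda.$$
Letting $j\to\infty$ and then $\lambda\to0$ gives $M(\beta,t)=0$. Symmetrically $M(\alpha,t)=0$. Thus $(\alpha,\beta)$ stays dry.

If $\alpha=\inf\Omega$ and $\beta\in\Omega$, conservativity gives $M\ge0$ at all times. Choose any $c<\beta$ in $\Omega$ and repeat the argument with $p^+$ alone. The opposite case is symmetric. If $(\alpha,\beta)=\Omega$, conservativity gives $h\equiv0$. This proves Theorem 1. ∎

## 4. A sharp bound for the averaged velocity

We now use the notation of §1.2. Mass conservation and (b) give $h^\varepsilon\le K_0$, uniformly in $\varepsilon$.

A *profile* is a function $u\in C^1([0,R])$, locally $H^3$ where positive, such that
$$0\le u\le K_0,\qquad\int u=1,\qquad u'(0)=u'(R)=0,\qquad D=D(u)<\infty.$$
Constants may depend on $K_0,R,\nu$, and $\varepsilon$ is small. We write $D_P$ for the part of $D$ carried by a set $P$.

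### 4.1 Slope bounds

For $\delta>0$, a *$\delta$-branch* is a component of $\{u'>0,\ S>\delta^2\}$. The following lemma refines the Lipschitz estimate of [DM].

**Lemma 6.** *On a $\delta$-branch $P=(x_1,x_2)$ we have $S(x_1)=\delta^2$ and*
$$\delta\,(S-\delta^2)^2\le C\,\frac{1+\ln_+(u/\varepsilon)}L\,D_P.\tag{10}$$
*On all of $\{u>0\}$,*
$$S_+^{5/2}\le C\,\frac{1+\ln_+(u/\varepsilon)}L\,D,\qquad |u'|^5\le CD,\qquad uu''\le C(D/L)^{2/5}.\tag{11}$$

*Proof.* Since $(u'^2/u)'=-Su'/u^2$, for $y<x$ in $P$ we have
$$u'(y)^2\ge\delta^2\big(1-u(y)/u(x)\big).$$
In particular $u'(x_1)>0$. So $x_1$ is neither a wall nor a zero of $u$, and therefore $S(x_1)=\delta^2$. Moreover
$$\int_{x_1}^x\frac{u^2}{m(u)}\le\frac1\delta\int_0^{u(x)}\frac{v^2}{m(v)}\Big(1-\frac v{u(x)}\Big)^{-1/2}dv\le\frac C\delta\Big(1+\ln_+\frac{u(x)}\varepsilon\Big).$$
Now (3) and Cauchy–Schwarz give (10).

Taking $\delta^2=S(x)/2$ proves the first bound in (11) where $u'>0$. Reflection handles $u'<0$. Critical points with $S>0$ are isolated, so continuity handles them. At a nonzero maximum of $|u'|$ we have $u'^2=S$, which gives the second bound. The third is Lemma 3 with $n=3$. ∎

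### 4.2 The averaged velocity

Put $M(x)=\int_0^xu$ and $d=1/L$. On the interval
$$A=\{x>d:\ \varepsilon^2<2M(x)<d^2\}$$
define the logarithmic mass level and an effective slope by
$$z=\frac{\ln(2M/\varepsilon^2)}{2L}\in(0,z_1),\qquad q=\frac{u^2}{2M},\qquad\text{where }z_1=1-\frac{\ln L}L.$$
As identities between measures on $A$,
$$dz=\frac{u\,dx}{2LM},\qquad dq=2L(u'-q)\,dz.\tag{12}$$

Let $s=\|u'\|_\infty$. For $x\in A$ we have $M(x)\ge\int_0^d(u(x)-sy)_+dy$. If $u(x)\le sd$, this gives $q\le s$. Otherwise it gives $ud\le2M<d^2$, so $q\le1$. Hence $q\le C(1+D)^{1/5}$ on $A$.

Our weight is the decreasing probability density
$$w(z)=\tfrac25\big(1+z^{-1/3}\big),\qquad0<z\le1.$$
The averaged outward velocity of the left front is
$$\mathcal V(u)=-\int_A\frac{w(z)}{2M}\,m(u)u'''\,dx.$$
Since $\nu\ge1$, we have $m(u)\le2u^3+\varepsilon^2u$. Cauchy–Schwarz and (12) therefore give, for measurable $A'\subset A$,
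$$\int_{A'}\frac{w}{2M}\,m|u'''|\,dx\le D^{1/2}\Big(\int_{A'}w^2\big(2q+e^{-2Lz}\big)dz\Big)^{1/2}\le C(1+D)^{3/5}.\tag{13}$$

The weight is chosen for the following inequality. Equality holds on Voinov's profile $q=\sigma=\theta z^{1/3}$.

**Lemma 7.** *Let $k(z)=\frac1{15}(z^{-1}-z^{-2/3})$. On $(0,1]$ we have $k\ge0$ and $k'<0$. For $\theta>0$ and $0\le q\le\sigma$,*
$$\tfrac14\Big(\tfrac56\theta^2wq+5k\sigma^3\Big)^2+k'\sigma^6\le\tfrac19\theta^5wq.$$

*Proof.* With $r=z^{1/3}$,
$$\tfrac56w=\frac{1+r}{3r},\qquad5k=\frac{1-r}{3r^3},\qquad k'=-\frac{3-2r}{45r^6}.$$
By convexity in $q$ it suffices to check $q=0$ and $q=\sigma$. For $q=0$,
$$\tfrac{25}4k^2+k'=-\frac{(7-5r)(1+r)}{180r^6}<0.$$
For $q=\sigma=\theta rs$ with $s>0$, the claim reads
$$F(s):=5s\big(1+r+(1-r)s^2\big)^2-4(3-2r)s^5\le8(1+r).$$
This holds because $F(1)=8(1+r)$ and
$$F'(s)=5(1+r)(1-s^2)\big(1+r+(7-5r)s^2\big).\qquad∎$$

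Let $D^-$ and $D^+$ be the parts of $D$ on $\{M<1/2\}$ and $\{M>1/2\}$.

**Proposition 8.** *Fix $K,\theta>0$. As $\varepsilon\to0$, uniformly over profiles with $D\le K$,*
$$\mathcal V(u)\le\frac6{5\theta^2}D^-+\frac2{15}\theta^3+o(1).$$

*Proof.* Fix $\delta\in(0,1)$. The terms $O(\cdot)$ and $o(1)$ below may depend on $\delta,K,\theta$, but not on $u$. The quantities $u'$, $S_+$ and $q$ are bounded in terms of $K$.

Call a $\delta$-branch *steep* if $S>4\delta^2$ somewhere on it. By (10), there are at most $CK\delta^{-5}$ steep branches.

**Step 1: outside the steep branches.** Let $A'$ be $A$ with the steep branches removed. The last bound in (11) gives $u'\le3\delta$ on $A'$ for small $\varepsilon$. Since $A'$ has $O(1)$ components, (12) gives
$$\int_{A'}q\,dz\le3\delta+O(1/L).$$
As $w\in L^{5/2}(0,1)$, Hölder's inequality yields $\int_{A'}w^2q\,dz\le C_K\delta^{1/5}+o(1)$. By (13), $A'$ contributes at most $C_K\delta^{1/10}+o(1)$ to $\mathcal V$.

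**Step 2: comparing slopes on a steep branch.** Let $P$ be a steep branch meeting $A$, with its part to the right of $A$ removed. On $P$ put
$$\zeta=\frac{\ln(u/\varepsilon)}L,\qquad d\xi=\frac{dx}{Lu}.$$
Then $d\zeta=u'\,d\xi$. On $P\cap A$ we have $dz=q\,d\xi$ and $\zeta=z+\ln q/(2L)$.

For small $\varepsilon$, (11) gives $\zeta\ge\zeta_0(\delta,K)>0$ on $P$. Since $\zeta$ increases along $P$, also $\zeta\le z_1+O(1/L)\le1$. It follows that $m(u)=(1+o(1))u^3$ on $P$. On $P\cap A$ it follows that $z\ge\zeta_0/2$ and
$$q\,|w(z)-w(\zeta)|=O\big(q|\ln q|/L\big)=o(1).$$

By (3), $(S-u'^2)\,d\xi=-2L^{-1}u''dx$. Hence
$$\delta^2\int_Pd\xi\le\int_PS\,d\xi=\int_Pu'\,d\zeta+O(1/L)=O(1).$$
By (11), $L^{-1}\int_P(u'')_+dx=\int_P(uu'')_+d\xi=o(1)$. Since $\int_Pu''dx=O(1)$, we conclude that
$$\int_P|S-u'^2|\,d\xi=\frac2L\int_P|u''|\,dx=o(1).\tag{14}$$

Next, (12), integration by parts and (14) give
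$$\int_{P\cap A}q(u'-q)^2d\xi=\frac1{2L}\int_{P\cap A}(u'-q)\,dq=\frac1{2L}\Big(O(1)-\int_{P\cap A}qu''dx\Big)=o(1).$$
Since $(q-u')_+^3\le q(u'-q)^2$, these two estimates show that
$$\int_P|u'-\sqrt S|\,d\xi+\int_{P\cap A}(q-\sqrt S)_+\,d\xi=o(1).\tag{15}$$

**Step 3: applying Lemma 7.** Set $\sigma=(S-\delta^2)^{1/2}$ on $P$. Let $\tilde q=\min\{q,\sigma\}$ on $P\cap A$ and $\tilde q=0$ on $P\setminus A$. On $P\cap A$,
$$(q-\tilde q)^2\le q\big(\delta+(q-\sqrt S)_+\big).$$
Summing over the branches and using (15),
$$\sum_P\int_{P\cap A}w(z)^2(q-\tilde q)^2d\xi\le\delta\int_0^1w^2+o(1).$$

By (3), $D_P\ge\frac14\int_PS_\xi^2\,d\xi$, and the contribution of $P\cap A$ to $\mathcal V$ is $\frac12\int_{P\cap A}(m/u^3)\,w(z)\,qS_\xi\,d\xi$. Together with Step 1 and Cauchy–Schwarz, this gives
$$\mathcal V\le\sum_PV_P+C_K\delta^{1/10}+o(1),\qquad V_P:=\frac12\int_Pw(\zeta)\tilde qS_\xi\,d\xi.$$

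The function $k(\zeta)\sigma^5$ vanishes at the left end of $P$ and is nonnegative at the right end. Add the integral of its derivative. With $w,k,k'$ evaluated at $\zeta$, we obtain
$$\begin{aligned}
\tfrac56\theta^2V_P-D_P
&\le\int_P\Big[\tfrac12\big(\tfrac56\theta^2w\tilde q+5k\sigma^3\big)S_\xi-\tfrac14S_\xi^2+k'u'\sigma^5\Big]d\xi\\
&\le\int_P\Big[\tfrac14\big(\tfrac56\theta^2w\tilde q+5k\sigma^3\big)^2+k'\sigma^6\Big]d\xi+o(1)\\
&\le\frac{\theta^5}9\int_{P\cap A}w(z)\,dz+o(1).
\end{aligned}$$
The second line uses (15), $k'<0$ and $\sqrt S\ge\sigma$. The third uses Lemma 7 and $\tilde q\le q$.

The sets $P$ are disjoint and lie in $\{M<1/2\}$, and $\int_0^1w=1$. Sum over $P$, let $\varepsilon\to0$, and then let $\delta\to0$. ∎

## 5. Proof of Theorem 2

For a profile with $\int uu''^2<\infty$ and for $0<\kappa\le\infty$, integration by parts on each component of $\{u>0\}$ gives
$$\Big(\int_{\{u<\kappa\}}u'^2\Big)^2=\Big(\int\min\{u,\kappa\}\,u''\Big)^2\le\int\min\{u,\kappa\}\int uu''^2.\tag{16}$$

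This also explains (b) for $s>0$. At fixed $\varepsilon$, the positive approximations satisfy the energy identity and a uniform bound on $\iint hh_{xx}^2$. They converge uniformly, and smoothly where the limit is positive. By (16) they converge in $L^2_tH^1_x$, so along a subsequence their energies converge at almost every time.

Directly from the definition of $B_\varepsilon$, uniformly for $0<s\le K_0$,
$$B_\varepsilon(s)=\frac{\ln_+(s/\varepsilon)+O(1)}L,\qquad\big(LB_\varepsilon'(s)\big)^2m(s)\le C.\tag{17}$$
Thus the last term in (c) is $O(L^{-1/2})$ on bounded time intervals. Taking $\phi\equiv1$ shows that $\iint h^\varepsilon(h^\varepsilon_{xx})^2\le C$.

Put $\ell_0=b_0-a_0$. It suffices to prove the theorem along a subsequence of any sequence $\varepsilon\to0$.

### Step 1: the averaged fronts

For $0\le z\le1$, let $X^-(z,t)$ be the first point with $2M=\varepsilon^{2-2z}$. Let $X^+(z,t)$ be the last point with $2(1-M)=\varepsilon^{2-2z}$. Define
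$$a^\varepsilon=\int_0^{z_1}\max\{X^-,d\}\,w\,dz,\qquad b^\varepsilon=R-\int_0^{z_1}\max\{R-X^+,d\}\,w\,dz.$$
These differ uniformly by $o(1)$ from $\int_0^1X^-w\,dz$ and $\int_0^1X^+w\,dz$. In particular $a^\varepsilon(0)\to a_0$ and $b^\varepsilon(0)\to b_0$.

We have $\max\{X^-,d\}=d+\int_d^R\mathbf 1_{\{2M<\varepsilon^{2-2z}\}}dx$ and $M_t=-Lm(h)h_{xxx}$. Fubini's theorem and the chain rule show that $a^\varepsilon$ is absolutely continuous, with
$$-\dot a^\varepsilon=\mathcal V(h^\varepsilon).$$
To justify the chain rule, first truncate $w$, and then remove the truncation using (13). The reflected identity holds for $b^\varepsilon$.

By (13) and (b), both fronts are bounded in $W^{1,5/3}(0,T)$ for each $T$. After extraction they converge locally uniformly to absolutely continuous functions $\bar a,\bar b$, with
$$|\bar a(t)-a_0|+|\bar b(t)-b_0|\le Ct^{2/5}\qquad(t\le1).\tag{18}$$

By Helly's theorem we may assume that $E(h^\varepsilon(t))\to\bar E(t)$ on a set $G$ of full measure, with $\bar E$ nonincreasing. We choose $G$ so that (b) holds for all $s\in G$. We may also assume that the measures $D^\pm dt$ converge weakly. The densities $\mu^\pm$ of the absolutely continuous parts of their limits satisfy $\mu^-+\mu^+\le-\bar E'$ a.e.

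Apply Proposition 8 where $D\le K$. Where $D>K\ge1$, use $|\mathcal V|\le CK^{-2/5}D$. Let $\varepsilon\to0$ and then $K\to\infty$, and take absolutely continuous parts. For a.e. $t$ we obtain
$$-\bar a'\le\frac{6\mu^-}{5\theta^2}+\frac{2\theta^3}{15},\qquad\bar b'\le\frac{6\mu^+}{5\theta^2}+\frac{2\theta^3}{15}.\tag{19}$$
This holds simultaneously for all rational $\theta>0$, and hence for all $\theta>0$.

### Step 2: two lower bounds for the width

Let $y=\bar b-\bar a$. Let $T_1>0$ be the first time at which $\bar a=0$ or $\bar b=R$, with $T_1=\infty$ if there is none.

If $2M(x,t)\ge d^2$, then $a^\varepsilon(t)\le\max\{x,d\}$. This and its reflection give the following confinement property:

> If $t_\varepsilon\to t<T_1$, every uniform limit of $h^\varepsilon(t_\varepsilon)$ has mass one and is supported in $[\bar a(t),\bar b(t)]$.

Among $H_0^1$ functions of mass one on an interval of length $y$, the parabola uniquely minimizes $E$, with value $6/y^3$. Therefore
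$$\bar\ell(t):=\big(6/\bar E(t)\big)^{1/3}\le y(t)\qquad(t\in G,\ t<T_1).\tag{20}$$

The mass outside $[X^-,X^+]$ is $\varepsilon^{2-2z}$. Hence
$$|\{h^\varepsilon>\varepsilon^{1-z}\}|\le X^+-X^-+\varepsilon^{1-z}.$$
Integrate in $z$ and use (17). Both $X^+-X^-$ and $w$ are nonincreasing in $z$, so Chebyshev's integral inequality gives
$$\int B_\varepsilon(h^\varepsilon)\le\int_0^1(X^+-X^-)\,dz+o(1)\le b^\varepsilon-a^\varepsilon+o(1).\tag{21}$$

By (16) with $\kappa=\infty$, we have $\int hh_{xx}^2\ge4E(h)^2$. Combining this with (c) for $\phi\equiv1$ and with (21),
$$\ell_0+\int_0^t144\,\bar\ell^{-6}\,ds\le y(t).\tag{22}$$

### Step 3: the initial layer

We claim that
$$\bar\ell(0+)\ge\ell_0.\tag{23}$$
Following an idea of [DM], we use the local entropy inequality to exclude contact points inside $(a_0,b_0)$. Fix $0\le\phi\in C_c^\infty(\Omega)$ with $\{\phi>0\}=(a_0,b_0)$.

Consider any profiles $u_\varepsilon$ for which $D(u_\varepsilon)+\int u_\varepsilon u_\varepsilon''^2$ is bounded as $\varepsilon\to0$. By (11), a subsequence converges uniformly to a Lipschitz function $v$. Since $\int u_\varepsilon^3u_\varepsilon'''^2\le D/L\to0$, the convergence is locally $C^2$ on $\{v>0\}$, and $v'''=0$ there. By (16) and the Lipschitz bound, $u_\varepsilon'\to v'$ in $L^3(\Omega)$.

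Fatou's lemma and integration by parts on each parabolic component $(\alpha_i,\beta_i)$ of $\{v>0\}$ now give
$$\liminf\mathcal T_\phi(u_\varepsilon)\ge\mathcal T_\phi(v)=\frac13\sum_i\Big(\phi(\alpha_i)|v'(\alpha_i+)|^3+\phi(\beta_i)|v'(\beta_i-)|^3\Big)\ge0.\tag{24}$$

Since $D(h^\varepsilon)+\int h^\varepsilon(h^\varepsilon_{xx})^2$ is bounded in $L^1(0,1)$, (24) shows that the negative part of $\mathcal T_\phi(h^\varepsilon)$ tends to zero in measure. By (11) it is at most $C(1+D)^{3/5}$, so it tends to zero in $L^1(0,1)$.

On the other hand, $\int\phi B_\varepsilon(h_0)\to\int\phi$ and $B_\varepsilon(h^\varepsilon)\le1+o(1)$. So (c) gives $\limsup\int_0^1\mathcal T_\phi(h^\varepsilon)\le0$. Therefore $\mathcal T_\phi(h^\varepsilon)\to0$ in $L^1(0,1)$.

Take a small $\tau$ with $\tau,2\tau\in G$, and put $\omega=\bar E(\tau)-\bar E(2\tau)+\tau$. Then $\omega\to0$ as $\tau\to0$. By (b) and Markov's inequality, there are times $t_\varepsilon\in G\cap(\tau,2\tau)$ at which
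$$D\le2\omega/\tau,\qquad\int h^\varepsilon(h^\varepsilon_{xx})^2\le C/\tau,\qquad\mathcal T_\phi(h^\varepsilon)\to0.$$

Let $v$ be a limit of these profiles. By confinement and (18), its support lies within $C\tau^{2/5}$ of $[a_0,b_0]$. Each of its components is thus a parabolic arc with nonzero slopes at both ends. By (24), none of these ends lies in $(a_0,b_0)$.

A component meeting $(a_0,b_0)$ must therefore contain it, and has energy at most $6/\ell_0^3$. The other components have total length at most $C\tau^{2/5}$. By (11) their slopes are at most $C(\omega/\tau)^{1/5}$. Hence
$$\bar E(2\tau)\le E(v)\le6/\ell_0^3+C\omega^{2/5}.$$
Letting $\tau\to0$ proves (23).

### Step 4: the bounds match

Add the inequalities (19) with $\theta=6/\bar\ell^2$. Since $-\bar E'=\frac12\theta^2\bar\ell'$, we get
$$y'\le\tfrac35\bar\ell'+\tfrac25\cdot144\,\bar\ell^{-6}\quad\text{a.e. on }(0,T_1).$$
The function $\bar\ell$ is nondecreasing. Integrating and using (23) therefore gives
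$$y(t)\le\tfrac35\bar\ell(t)+\tfrac25\Big(\ell_0+\int_0^t144\,\bar\ell^{-6}ds\Big).$$
By (20) and (22), the right side is a convex combination of two numbers that are at most $y(t)$. Hence
$$y=\bar\ell=\ell_0+\int_0^t144\,\bar\ell^{-6}ds.$$
This holds on $G\cap(0,T_1)$, and then on all of $(0,T_1)$ by monotonicity and continuity. Thus $\bar\ell^7=\ell_0^7+1008t$, that is, $\bar\ell=\ell$.

Both inequalities in (19) must now be equalities at $\theta=6/\ell^2$, for a.e. $t$. They hold for every $\theta>0$, so this value minimizes each right side. Differentiating in $\theta$ gives $\mu^\pm=\theta^5/6$, and hence
$$\bar b'=-\bar a'=\frac{\theta^3}5+\frac{2\theta^3}{15}=\frac{\theta^3}3.$$
Therefore $\bar a=a$, $\bar b=b$ and $T_1=T_*$.

Finally let $t_\varepsilon\to t\in(0,T_*)$. By (b) and continuity of $\bar E$,
$$\limsup E(h^\varepsilon(t_\varepsilon))\le6/\ell(t)^3.$$
Every weak $H^1$ limit has mass one and is supported in $[a(t),b(t)]$. It is therefore the minimizing parabola. The energies converge, so the convergence is strong. As $t_\varepsilon$ was arbitrary, it is locally uniform in time.

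By (17), $B_\varepsilon(h^\varepsilon(t))\to1$ boundedly on $(a(t),b(t))$. By (21), its integral over the complement tends to zero. This proves Theorem 2. ∎
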